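\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{mainresult}{Main Result}
\newtheorem{maincorollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\ba}{\bs{a}}
\newcommand{\bg}{\bs{\gamma}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\ind}[1]{\mathbf{1}\{#1\}}
\newcommand{\Reg}{\overline{\mathrm{Reg}}}
\newcommand{\PPAD}{\mathsf{PPAD}}
\newcommand{\PPADS}{\mathsf{PPADS}}
\newcommand{\PLS}{\mathsf{PLS}}
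\newcommand{\CLS}{\mathsf{CLS}}
\newcommand{\Sink}{\textsc{Sink}}
\newcommand{\tr}{\operatorname{tr}}

\title{\bfseries Correlated Equilibrium Is PPADS-Complete,\\ With or Without Valuable Information}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Proposals for auditing pricing algorithms ask that play form a correlated equilibrium (CE), and sometimes that it also be \emph{information-value-free (IVF)}: no player earns more than some fixed action would. In games with many players, an exact CE can be computed in polynomial time [Papadimitriou and Roughgarden, JACM'08], and finding an IVF coarse correlated equilibrium (IVFCCE) is in CLS [Anagnostides and Zheng, 2026]. Both results assume that expected payoffs under independent play can be evaluated exactly. We determine the complexity of these equilibria without that assumption.

We prove that computing a CE, a CCE or an IVFCCE, as an explicit list of action profiles, is PPADS-complete, both exactly and to exponential precision. The class PPADS contains PPAD, and strictly so relative to an oracle. Correlated equilibrium in succinct games is therefore at least as hard as Nash equilibrium in bimatrix games, and presumably harder. Hardness holds already in \emph{weighted congestion games} with two strategies per player and nondecreasing piecewise-linear costs.

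The matching upper bounds hold for every game whose payoffs are computed by a circuit. For IVFCCEs, which form a nonconvex set, we give a rescaled version of Blackwell approachability that yields an exact solution after polynomially many rounds, each making two oracle calls. Whether IVFCCE is CLS-complete when expectations are available remains open.
\end{abstract}

\tableofcontents

\section{Introduction}

When software sets prices, a regulator cannot rely on finding an agreement, because learning algorithms can reach high prices without one \citep{CCDP20}. The regulator can still inspect the record of play. \citet{HLZ24} propose to certify a seller whose record has low swap regret. If all sellers pass this test, their play approximates a \emph{correlated equilibrium} \citep{Aum74}. \citet{HWZ26} study a second test, modeled on rules against the use of competitors' private data: no seller should earn more than it could have earned with a fixed action. Equilibria that pass the second test are called \emph{information-value-free}.

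A standard of conduct is reasonable only if it can be met, and correlated equilibrium owes much of its standing to the belief that it can. It is the solution of a linear program. \citet{PR08} showed how to solve that program in many-player games, where it has exponentially many variables. Their theorem has two hypotheses. Each player must have polynomially many actions, and the game must have the \emph{polynomial expectation property}: expected payoffs under independent mixed strategies must be computable exactly in polynomial time. The first hypothesis was recently shown to be indispensable \citep{ADFGSZ26}. The second is also a standing assumption of \citet{AZ26}, who began the study of information-value-free equilibria in succinct games.

The second hypothesis fails in ordinary markets. Suppose that firms with different capacities decide which markets to enter, and that the price in each market falls with the total capacity present. Up to rescaling and additive constants, this is a weighted congestion game. The payoffs at any given profile are easy to compute, but expected payoffs involve counting subset sums.

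\paragraph{Model.} A game has players $[n]$, action sets $\cA_i$, and utilities $u_i:\cA\to[0,1]$ on $\cA=\prod_i\cA_i$. Let $d=\sum_i|\cA_i|$. The \emph{regret vector} $\bs v(\ba)\in[-1,1]^d$ of a profile $\ba$ has coordinates
\[
v_{i,b}(\ba)=u_i(b,\ba_{-i})-u_i(\ba),\qquad i\in[n],\ b\in\cA_i .
\]
For a distribution $\mu$ on $\cA$, we write $\bs v(\mu)=\E_{\ba\sim\mu}\bs v(\ba)$ and $\Reg_i(\mu)=\max_b v_{i,b}(\mu)$.

\begin{definition}
A distribution $\mu$ is an \emph{$\epsilon$-CCE} if $\Reg_i(\mu)\le\epsilon$ for all $i$. It is an \emph{$\epsilon$-CE} if $\E_\mu[u_i(\phi(a_i),\ba_{-i})-u_i(\ba)]\le\epsilon$ for all $i$ and all maps $\phi:\cA_i\to\cA_i$. If in addition $\Reg_i(\mu)\ge-\epsilon$ for all $i$, it is an \emph{$\epsilon$-IVFCCE} or an \emph{$\epsilon$-IVFCE}, respectively. An equilibrium is \emph{exact} if $\epsilon=0$.
\end{definition}

Under the polynomial expectation property, \citet{AZ26} proved that IVFCE is $\PPAD$-complete. They also proved that IVFCCE, with $\epsilon$ in binary, lies in $\CLS=\PPAD\cap\PLS$ and is at least as hard as the P-matrix linear complementarity problem (P-LCP). Without the property, even an ordinary CE needs exponentially many payoff queries \citep{BB15,HN18}. Query bounds, however, do not apply to a game whose description is in hand, and they do not identify a complexity class.

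\begin{quote}\centering
\emph{How hard are correlated equilibria, and their information-value-free refinements,\\ when all we can compute is the payoff of a given action profile?}
\end{quote}

\subsection{Our results}

The answer is the class $\PPADS$ \citep{Pap94,BCEIP98}. Its defining problem is to find a sink in a succinct directed graph made of paths and cycles, given a source. In $\PPAD$, another source is also an acceptable answer. Hence $\PPAD\subseteq\PPADS$, and the inclusion is strict relative to an oracle \citep{BCEIP98}. Throughout, an equilibrium must be output as a list of profiles with their probabilities; Section~\ref{sec:rep} discusses this convention.

\subsubsection{Hardness}

Our lower bound concerns the weakest of the four notions, so it applies to all of them.

\begin{mainresult}\label{main:hard}
Computing an $\epsilon$-CCE, with $\epsilon>0$ given in binary, is $\PPADS$-hard in weighted congestion games. This holds even when every player has two strategies and every cost function is nondecreasing and piecewise linear with at most four pieces.
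\end{mainresult}

Unweighted congestion games have the polynomial expectation property, so their correlated equilibria are computable in polynomial time \citep{PR08}. Even their mixed Nash equilibria are only $\CLS$-complete \citep{BR21}. Weights thus move correlated equilibrium from $\mathsf P$ to a class that is not believed to be contained in $\PPAD$. High precision is essential here, since regret matching with sampled actions finds an $\epsilon$-CE in randomized time polynomial in $1/\epsilon$ and the input length \citep{HM00}.

\subsubsection{Membership}

The lower bound is tight, even for arbitrary payoff circuits.

\begin{mainresult}\label{main:member}
In games whose payoffs are computed by a circuit, computing an exact CE and computing an exact IVFCCE both belong to $\PPADS$.
\end{mainresult}

\begin{maincorollary}\label{cor:complete}
Computing a CCE, a CE or an IVFCCE, exactly or with $\epsilon$ in binary, is $\PPADS$-complete in circuit games and in weighted congestion games. The same holds for IVFCE when every player has two actions.
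\end{maincorollary}

Both the polynomial-time algorithm of \citet{PR08} and the $\CLS$ bound of \citet{AZ26} therefore need an assumption beyond efficient payoff evaluation, unless $\PPADS$ collapses to polynomial time or to $\CLS$, respectively. Corollary~\ref{cor:complete} also shows that, in general succinct games, requiring a CCE to be information-value-free adds no complexity. Table~\ref{tab:summary} compares the two settings.

\begin{table}[t]
\centering
\caption{Complexity in succinct games with $\epsilon$ in binary. The last column is proved here.}
\label{tab:summary}
\smallskip
\begin{tabular}{@{}lll@{}}
\toprule
Equilibrium & With polynomial expectation & Circuit or weighted congestion games\\
\midrule
CCE, CE & $\mathsf P$ & $\PPADS$-complete\\
IVFCCE & in $\CLS$, P-LCP-hard & $\PPADS$-complete\\
IVFCE & $\PPAD$-complete & $\PPADS$-hard; complete with two actions\\
\bottomrule
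\end{tabular}
\end{table}

\paragraph{What we do not prove.} \citet{AZ26} conjecture that IVFCCE is $\CLS$-complete under the polynomial expectation property. We neither prove nor refute this. Our algorithm does reduce their problem to a matrix problem that does not mention games (Corollary~\ref{cor:pe}). We also leave open whether IVFCE lies in $\PPADS$ when players have three or more actions.

\subsection{Technical overview}

Suppose that each player has two actions, so that the profiles form a cube. Along each edge of the cube, send a flow equal to what the switching player gains. Let $G(\ba)$ be the net flow out of $\ba$. Every CCE has $\E[G]\le0$, so its support contains a vertex with nonpositive net outflow. \citet{HN18} used this observation for their query bound. Our starting point is that finding such a vertex is a $\PPADS$ problem: split the flow into unit paths, and follow one to its end.

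\paragraph{Hardness by counting twice.} We need a congestion game in which $G$ is positive except at profiles that encode a solution. A resource can test one linear equation on its users' weights. As in the hardness of subset sum \citep{Kar72}, one equation can check a whole partial computation. The difficulty is that \emph{all} users of a resource pay its cost, so each test creates unwanted flow on many edges. We pair each resource with a second one that fires on the same event and cancels the cost for all but ten players. Those ten can then redistribute flow arbitrarily among their own action profiles.

Given successor and predecessor circuits $S$ and $P$, we join them into one cyclic network. Starting from the input of $S$, we gather the uniform distribution onto the consistent labelings of the network, one gate at a time. Some mass gets stuck, and it does so only at sinks. Starting from the input of $P$ gives a second flow, whose mass gets stuck only at sources. The difference of the two flows runs from sources to sinks. We then spread the surplus of the known source over the whole cube.

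\paragraph{Membership by rescaled approachability.} For a CE, we run the ellipsoid method with the $\PPADS$ problem above as its separation oracle. This does not work for an IVFCCE, whose regret vector must lie in the nonconvex set
\begin{equation}\label{eq:Gamma}
\Gamma=\Bigl\{\bg\in\R^d:\ \max_{b\in\cA_i}\gamma_{i,b}=0\text{ for all }i\in[n]\Bigr\}.
\end{equation}
The $\PLS$ argument of \citet{AZ26} follows regret matching for exponentially many rounds, whereas we can afford only polynomially many oracle calls.

The profiles played so far can be reweighted, which repairs any error inside a certain ellipsoid. We therefore approach $\Gamma$ in the norm of that ellipsoid, taking steps as large as the norm allows. The ellipsoid grows geometrically, and so does the total weight of the profiles. Approachability normally uses a nearest point of the target, and we do not know how to find one in a skewed norm. We use a \emph{secant projection} instead. It is given by a Brouwer fixed point, and it never increases the distance.

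\subsection{Additional related literature}

Our purification step applies the existence proof of \citet{HS89} and \citet{NM90}. \citet{JL15} showed that a pure separation oracle suffices for an exact CE, and implemented one by conditional expectations. We replace that implementation by a call to $\PPADS$. The algorithm for IVFCCEs combines the argument of \citet{Bla56} with a determinant potential of the kind used in online Newton methods \citep{HAK07} and in rescaling algorithms for conic feasibility \citep{DVZ20}.

\paragraph{Hardness of correlated equilibria.} \citet{ADFGSZ26} prove $\PPAD$-completeness in polytope games, and \citet{CHPS26} study extensive-form games. There each player has exponentially many pure strategies, while our hard games have two. Circuit games were studied by \citet{SV12}. For weighted congestion games, deciding whether a pure Nash equilibrium exists is $\mathsf{NP}$-complete \citep{DS08}. To our knowledge, no hardness result was known for finding an arbitrary correlated equilibrium in these games.

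\paragraph{The class $\PPADS$.} \citet{KPPY26} recently showed that finding a Nash equilibrium of positive index is $\PPADS$-complete. The counting identity behind our reduction is in the spirit of the correspondence between $\PPADS$ and Sherali--Adams proofs \citep{GHJMPRT24}.

\paragraph{Evidence for the hardness of IVFCCEs.} \citet{AZ26} point to simple stochastic games, which reduce to P-LCP. A polynomial-time algorithm for those games has since been announced by OpenAI; see the exposition of \citet{Fea26}. No such algorithm is known for P-LCP \citep{MVV26}. Our lower bound does not depend on either problem, and $\PPADS$ is hard under cryptographic assumptions because $\PPAD$ is \citep{JKKZ21}.

\section{Additional preliminaries}

\subsection{Input and output representations}\label{sec:rep}

A \emph{circuit game} consists of explicitly listed action sets, a positive integer $B$ in binary, and a Boolean circuit that maps each profile $\ba$ to the integers $Bu_i(\ba)\in[0,B]$.

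\paragraph{Weighted congestion games.} Player $i$ has a positive integer weight $w_i$, written in binary, and a list of strategies, each of which is a set of resources. The \emph{load} of a resource is the total weight of its users. Each resource has a nonnegative, nondecreasing, piecewise-linear cost function, given by its pieces. The cost $C_i(\ba)$ of player $i$ is the sum of the costs of the resources she uses, evaluated at their loads. We set $u_i=1-C_i/\bar C$ for an upper bound $\bar C$ on all costs. This is a circuit game. Some authors multiply $C_i$ by $w_i$, which changes neither the exact equilibria nor our results.

\paragraph{Outputs.} An equilibrium is output as a list of profiles with rational probabilities. Its length is bounded by a fixed polynomial that is large enough for the algorithms of Section~\ref{sec:member}; the hardness holds for every such polynomial. This is the format produced by \citet{JL15} and by the $\PLS$ argument of \citet{AZ26}, and it is the format of a record of play.

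Under the polynomial expectation property, mixtures of product distributions are also commonly allowed. Our hardness result does not cover that format. Without the property, it has no known efficient verification: in a weighted congestion game, an expected cost under uniform play can encode the number of subsets with a given total weight, which is $\#\mathsf P$-hard to compute.

\subsection{The class PPADS}

An instance of $\Sink$ consists of circuits $S,P:\{0,1\}^k\to\{0,1\}^k$ with $P(0^k)=0^k\ne S(0^k)$. A solution is a string $s$ with $P(S(s))\ne s$. The class $\PPADS$ consists of the total search problems that reduce to $\Sink$. Besides $\PPAD\subseteq\PPADS$, we use two known facts.

\begin{theorem}[\citealp{BJ12}]\label{thm:turing}
$\PPADS$ is closed under polynomial-time Turing reductions.
\end{theorem}

\begin{theorem}[\citealp{EY10}]\label{thm:brouwer}
Consider a family of maps $F$, each from a rational polytope to itself, that can be evaluated at rational points in polynomial time and whose Lipschitz constants are at most exponential in a polynomial of the input length. Given $\delta>0$ in binary, finding a point $\bs z$ with $\|F(\bs z)-\bs z\|_2\le\delta$ is in $\PPAD$.
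\end{theorem}

\section{Hardness in weighted congestion games}\label{sec:hard}

This section proves Main Result~\ref{main:hard}. Every player has actions $0$ and $1$, and $\ba^{\oplus i}$ denotes $\ba$ with the action of player $i$ switched. The \emph{total gain} at a profile is
\[
G(\ba)=\sum_{i\in[n]}\bigl(C_i(\ba)-C_i(\ba^{\oplus i})\bigr).
\]

\begin{lemma}\label{lem:support}
If $\epsilon<1/(2n\bar C)$, then every $\epsilon$-CCE has a profile with $G(\ba)<1$ in its support.
\end{lemma}

\begin{proof}
Since $v_{i,a_i}(\ba)=0$, we have $G(\ba)=\bar C\sum_i\bigl(v_{i,0}(\ba)+v_{i,1}(\ba)\bigr)$. Hence $\E_\mu[G]\le2n\bar C\epsilon<1$.
\end{proof}

We will build a game in which $G\ge1$ at every profile that does not reveal a solution of $\Sink$.

\subsection{Signed resources}

We first allow nonmonotone and negative costs. A \emph{signed resource} consists of a set $J$ of players, a pattern $\pi\in\{0,1\}^J$, an integer target $\theta\ge0$, and a rational charge $\kappa$. Player $j\in J$ uses it when $a_j=\pi_j$. Each user pays $\kappa$ if the load equals $\theta$, and pays nothing otherwise. The next lemma converts such resources into ordinary ones.

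\begin{lemma}[Monotone costs]\label{lem:monotone}
Given positive integer weights and a list of signed resources with integer charges, one can construct in polynomial time a weighted congestion game with the same total gain. It has two strategies per player, and every cost function has at most four pieces.
\end{lemma}

\begin{proof}
A signed resource with target $0$ charges nobody, so we delete it. We give every other one the cost function
\[
\ell\mapsto|\kappa|\,\ell+\kappa\max\{0,\,1-|\ell-\theta|\}.
\]
This is nonnegative and nondecreasing for $\ell\ge0$. At integer loads it equals the intended charge plus $|\kappa|\ell$.

It remains to cancel the linear term. Let $s_j=\ind{a_j=\pi_j}$. Through the linear term, each pair $j<l$ in $J$ contributes $|\kappa|w_ls_js_l$ to the cost of $j$ and $|\kappa|w_js_js_l$ to the cost of $l$. For each pair, add a resource with cost function $|\kappa|\ell$, used by $j$ when $s_j=1$ and by $l$ when $s_l=0$. With this resource included, the pair contributes
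\[
|\kappa|\,s_j(w_j+w_l)\quad\text{to }j,\qquad\quad
|\kappa|\,\bigl(w_l(1-s_l)+w_js_j\bigr)\quad\text{to }l .
\]
No product of two actions remains. So the extra cost of each player $i$, summed over all signed resources, has the form $f_i(a_i)+g_i(\ba_{-i})$. The second term does not affect $C_i(\ba)-C_i(\ba^{\oplus i})$. We make the first term constant by adding a private resource of constant cost $|f_i(1)-f_i(0)|$ to the strategy with the smaller value of $f_i$.
\end{proof}

Once the weights are fixed, we call a function on $\{0,1\}^n$ \emph{realizable} if it is the total gain of a list of signed resources. Rational linear combinations of realizable functions are realizable, by scaling the charges and concatenating the lists.

\subsection{The players and their weights}

Fix an instance $(S,P)$ of $\Sink$. We write both circuits using NAND gates, gates that copy one wire to two, and gates that discard a wire, so that every wire is used exactly once. We add identity gates $V_1,\dots,V_k$ and $Y_1,\dots,Y_k$ and connect everything in a cycle:
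\[
(V_1,\dots,V_k)\ \to\ S\ \to\ (Y_1,\dots,Y_k)\ \to\ P\ \to\ (V_1,\dots,V_k).
\]
In the resulting network, each wire joins two gates and each gate has at most three wires.

\paragraph{Registers.} There is one \emph{register} for each gate and one for each wire. A register \emph{touches} certain wires and has a set of \emph{labels}. A label $\lambda$ has one bit $\lambda_e$ for each wire $e$ that the register touches.
\begin{itemize}[itemsep=2pt]
\item The register of a gate touches the wires of the gate. It has one label for each assignment of values to the incoming wires, and that assignment determines the values of the outgoing wires. The bit $\lambda_e$ is the value of $e$ if $e$ is outgoing, and one minus its value if $e$ is incoming.
\item The register of a wire $e$ touches only $e$. Its labels are the bits $0$ and $1$.
\end{itemize}
The two gates of a wire agree on its value exactly when their bits on it sum to one. The register of the wire will stand in for a gate that has not yet been processed.

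There is one player $(r,\lambda)$ for each register $r$ and each of its labels $\lambda$. We identify a register with its set of players. In a profile, $r$ \emph{holds} $\lambda$ if $(r,\lambda)$ is the only player of $r$ with action $1$.

\paragraph{Weights.} Let $n$ be the number of players and $\beta=n+2$. Assign a position $p(r)$ to each register and a further position $q(e)$ to each wire, using distinct integers from an initial segment of $\{0,1,2,\dots\}$. Set
\[
w_{(r,\lambda)}=\beta^{p(r)}+\sum_{e\text{ touched by }r}\lambda_e\,\beta^{q(e)} .
\]
The weights are pairwise distinct, and their digits in base $\beta$ are $0$ or $1$. Adding the weights of any set of players therefore produces no carries. The digit of the sum at $p(r)$ counts the chosen players of $r$, and the digit at $q(e)$ is the sum of their bits on $e$.

\subsection{Two gadgets}

The first gadget moves flow among the profiles of a few players, conditional on a linear test of the others.

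\begin{lemma}[Local averaging]\label{lem:local}
Let $Q$ be a union of registers with at most ten players in total, and let $J$ be a set of players disjoint from $Q$. Let $\theta$ be an integer whose digits are $0$ or $1$ and vanish at $p(r)$ for every $r\subseteq Q$. Put
\[
T(\ba)=\ind{\textstyle\sum_{j\in J}w_ja_j=\theta}.
\]
If $h:\{0,1\}^Q\to\Z$ has mean zero, then $h(\ba_Q)\,T(\ba)$ is realizable with $O(1)$ signed resources. The denominators of their charges divide a universal constant.
\end{lemma}

\begin{proof}
Let $\varphi:\{0,1\}^Q\to\mathbb Q$ be a function to be chosen. For each $\pi\in\{0,1\}^Q$ we create two signed resources. A player $j\in J$ uses both when $a_j=1$.
\begin{itemize}[itemsep=2pt]
\item The first is used by $j\in Q$ when $a_j=\pi_j$. Its target is $\theta+\sum_{j\in Q}w_j$ and its charge is $\varphi(\pi)$.
\item The second is used by $j\in Q$ when $a_j\ne\pi_j$. Its target is $\theta$ and its charge is $-\varphi(\pi)$.
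\end{itemize}
No player of $J$ contributes at a position $p(r)$ with $r\subseteq Q$. These digits show that the first resource can meet its target only if all of $Q$ uses it, and the second only if nobody in $Q$ uses it. So both meet their targets on exactly the same event, namely $\ba_Q=\pi$ and $T(\ba)=1$. On that event the charges cancel for the players of $J$, and each player of $Q$ pays $\varphi(\pi)$.

Summing over $\pi$, each player of $Q$ has cost $\varphi(\ba_Q)T(\ba)$, and all other players have cost zero. Since $T$ does not depend on $\ba_Q$, the total gain is $(L\varphi)(\ba_Q)\,T(\ba)$, where
\[
(L\varphi)(\pi)=\sum_{j\in Q}\bigl(\varphi(\pi)-\varphi(\pi^{\oplus j})\bigr).
\]
The parity function $\chi_A$ of a set $A\subseteq Q$ satisfies $L\chi_A=2|A|\chi_A$. As $h$ has mean zero, its Fourier expansion is $h=\sum_{A\ne\emptyset}\hat h(A)\chi_A$. We take $\varphi=\sum_{A\ne\emptyset}\hat h(A)\chi_A/(2|A|)$, which gives $L\varphi=h$.
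\end{proof}

The second gadget sends flow from every profile to one known profile.

\begin{lemma}[Background flow]\label{lem:background}
For every profile $\ba^0$, the function $1-2^n\ind{\ba=\ba^0}$ is realizable with $n$ signed resources with integer charges.
\end{lemma}

\begin{proof}
Number the players by increasing weight. Let $D_i(\ba)=2^{n-i+1}\ind{a_j=a^0_j\text{ for all }j\ge i}$, with $D_{n+1}=1$. The $i$th resource is used by each $j\ge i$ when $a_j\ne a_j^0$. Its target is $w_i$ and its charge is $2^{n-i}$. Its other potential users are heavier than $i$, so it meets its target exactly when $i$ is its only user. Its total gain is therefore
\[
2^{n-i}\,\ind{a_j=a^0_j\text{ for all }j>i}\,\bigl(1-2\cdot\ind{a_i=a_i^0}\bigr)=D_{i+1}(\ba)-D_i(\ba).
\]
These terms sum to $D_{n+1}-D_1$.
\end{proof}

\subsection{Counting twice}

Let $U$ be a set of gates. Let $\mathcal R(U)$ consist of the registers of the gates in $U$ and of the wires with exactly one endpoint in $U$. Each wire with an endpoint in $U$ is touched by exactly two registers of $\mathcal R(U)$. A profile is \emph{$U$-consistent} if every register of $\mathcal R(U)$ holds a label and the two bits on each such wire sum to one. The other registers are unconstrained. Let $N(U)$ be the number of players in $\mathcal R(U)$, and define
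\[
\rho_U(\ba)=2^{N(U)}\,\ind{\ba\text{ is $U$-consistent}} .
\]
In particular, $\rho_\emptyset=1$.

For a gate $z\notin U$ and a $U$-consistent profile $\ba$, let $\operatorname{ext}_{U,z}(\ba)$ be the number of labels of $z$ that agree with the labels held in $U$ on all wires between $z$ and $U$. On other profiles we set $\operatorname{ext}_{U,z}=0$.

\begin{lemma}[Adding one gate]\label{lem:step}
The function $\rho_{U\cup\{z\}}-\operatorname{ext}_{U,z}\cdot\rho_U$ is realizable with $O(1)$ signed resources. They can be computed in polynomial time, and the denominators of their charges divide a universal constant.
\end{lemma}

\begin{proof}
Let $I$ be the set of wires between $z$ and $U$, and let $O$ be the set of the other wires of $z$. Let $Q$ be the union of the registers of $z$, $I$ and $O$. It has at most $4+3\cdot2=10$ players. Let $\mathcal R_0=\mathcal R(U)\setminus I$, and let $J$ be its set of players, which is disjoint from $Q$. Then
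\[
\mathcal R(U)=\mathcal R_0\cup I,\qquad\mathcal R(U\cup\{z\})=\mathcal R_0\cup\{z\}\cup O .
\]
Each wire in $I$ is touched by one register of $\mathcal R_0$. Every other wire is touched by two or by none.

For $\alpha\in\{0,1\}^I$, let $T_\alpha$ be the indicator of the following event: every register of $\mathcal R_0$ holds a label, the bits on each wire touched twice sum to one, and the single bit on each $e\in I$ is $1-\alpha_e$. Since there are no carries, $T_\alpha=\ind{\sum_{j\in J}w_ja_j=\theta_\alpha}$ for
\[
\theta_\alpha=\sum_{r\in\mathcal R_0}\beta^{p(r)}+\sum_{e\text{ touched twice}}\beta^{q(e)}+\sum_{e\in I}(1-\alpha_e)\beta^{q(e)} .
\]
This target satisfies the hypothesis of Lemma~\ref{lem:local}.

Let $m_\alpha$ be the number of labels $\lambda$ of $z$ with $\lambda_I=\alpha$. Writing $|z|$ for the number of labels of $z$, define two functions of $\ba_Q$:
\begin{align*}
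h_\alpha&=4^{|I|}\,\ind{\text{each }e\in I\text{ holds }\alpha_e},\\
h'_\alpha&=2^{|z|}4^{|O|}\,\ind{z\text{ holds some }\lambda\text{ with }\lambda_I=\alpha,\text{ and each }e\in O\text{ holds }1-\lambda_e}.
\end{align*}
Their means are $1$ and $m_\alpha$. By the definition of consistency,
\[
\rho_U=2^{|J|}\sum_\alpha h_\alpha T_\alpha,\qquad\rho_{U\cup\{z\}}=2^{|J|}\sum_\alpha h'_\alpha T_\alpha .
\]
Also, $\operatorname{ext}_{U,z}=m_\alpha$ wherever $h_\alpha T_\alpha>0$. The function in the statement thus equals
\[
2^{|J|}\sum_\alpha(h'_\alpha-m_\alpha h_\alpha)\,T_\alpha .
\]
There are at most eight terms, and Lemma~\ref{lem:local} realizes each of them.
\end{proof}

\begin{proof}[Proof of Main Result~\ref{main:hard}]
We add all the gates, one at a time, in two different orders. Let $\rho_{\mathrm{all}}$ denote $\rho_U$ when $U$ contains every gate.

\emph{The first order} is $V_1,\dots,V_k$, then the gates of $S$ in topological order, then $Y_1,\dots,Y_k$, and then the gates of $P$ in topological order.

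No wire joins two of the gates $V_j$, so each of the first $k$ steps has $\operatorname{ext}=2$ on consistent profiles. Multiplying the $j$th of these steps by $2^{k-j}$ and summing, Lemma~\ref{lem:step} shows that $\rho_{\{V_1,\dots,V_k\}}-2^k$ is realizable.

In each later step, all incoming wires of the new gate $z$ come from $U$, so $\operatorname{ext}_{U,z}\in\{0,1\}$. Put $\sigma_U=(1-\operatorname{ext}_{U,z})\rho_U$. Then $\rho_{U\cup\{z\}}-\rho_U+\sigma_U$ is realizable. Let $\sigma$ be the sum of the functions $\sigma_U$ over the later steps. It takes nonnegative integer values, and by telescoping,
\begin{equation}\label{eq:first}
\rho_{\mathrm{all}}-2^k+\sigma\quad\text{is realizable.}
\end{equation}

We claim that $\sigma$ is supported on solutions. Suppose that $\sigma_U(\ba)>0$. Then $\ba$ is $U$-consistent. So the gates $V_j$ hold the bits of a string $s$, and every other gate of $U$ holds its value in the computation of $P(S(s))$. The inputs of $z$ determine one label of $z$. That label can fail to agree with $U$ only on an outgoing wire that leads into $U$, which must enter some $V_j$. Hence $P(S(s))_j\ne s_j$, and $s$ solves the instance.

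\emph{The second order} is $Y_1,\dots,Y_k$, the gates of $P$, then $V_1,\dots,V_k$, and the gates of $S$. The same argument gives a function $\sigma'$ with nonnegative integer values such that
\begin{equation}\label{eq:second}
\rho_{\mathrm{all}}-2^k+\sigma'\quad\text{is realizable.}
\end{equation}
Give every $Y_j$ the value $0$, and extend this labeling gate by gate in the second order. Since $S(P(0^k))=S(0^k)\ne0^k$, the extension fails at some step $(U,z)$. Let $\ba^0$ be a $U$-consistent profile that holds the labeling reached at that step. It can be computed in polynomial time, and $\sigma'(\ba^0)\ge1$.

Subtracting \eqref{eq:first} from \eqref{eq:second} and applying Lemma~\ref{lem:background}, we find that
\[
G(\ba)=2^n\bigl(\sigma'(\ba)-\sigma(\ba)\bigr)+1-2^n\,\ind{\ba=\ba^0}
\]
is realizable. We have $G(\ba)\ge1$ whenever $\sigma(\ba)=0$. The realization uses $O(n)$ signed resources, and all weights, targets and charges have polynomially many bits. Multiplying the charges by a universal positive integer makes them integral and preserves the inequality.

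Finally, apply Lemma~\ref{lem:monotone}, compute a bound $\bar C$ on the costs, and set $\epsilon=1/(4n\bar C)$. By Lemma~\ref{lem:support}, every $\epsilon$-CCE has a profile with $\sigma(\ba)>0$ in its support. We go through the support, read the string held by $V_1,\dots,V_k$ whenever there is one, and output the first string that solves the instance.
\end{proof}

\section{Membership in PPADS}\label{sec:member}

This section proves Main Result~\ref{main:member}. Explicit distributions can be verified in polynomial time. By Theorem~\ref{thm:turing}, it therefore suffices to give polynomial-time algorithms that call a $\Sink$ oracle and succeed for all valid oracle answers.

\subsection{Purification without expectations}

The following lemma takes the place of the method of conditional expectations.

\begin{lemma}[Purification]\label{lem:purify}
Let $\bs x_i\in\Delta(\cA_i)$ be rational mixed strategies. Let $\ell_1,\dots,\ell_n$ be rational-valued functions on $\cA$, given by circuits and with a known common denominator, such that
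\begin{equation}\label{eq:line}
\sum_{b\in\cA_i}x_{i,b}\,\ell_i(b,\ba_{-i})=0\qquad\text{for all }i\text{ and }\ba_{-i}.
\end{equation}
A profile with $\sum_i\ell_i(\ba)\le0$ can be found in polynomial time with one call to $\Sink$.
\end{lemma}

\begin{proof}
Choose a positive integer $D$ of polynomial length such that $g_i(\ba)=D\,\ell_i(\ba)\prod_jx_{j,a_j}$ is always an integer. Take any $\ba^0$ in the support of $\bigotimes_j\bs x_j$. If $\sum_i\ell_i(\ba^0)\le0$, we are done. Otherwise $\sum_ig_i(\ba^0)>0$.

For each $\ba$ and $i$, create \emph{tokens} $(\ba,i,t)$ for $1\le t\le|g_i(\ba)|$. They are \emph{out-tokens} if $g_i(\ba)>0$ and \emph{in-tokens} if $g_i(\ba)<0$. Order the tokens lexicographically, and draw two kinds of edges.
\begin{itemize}[itemsep=2pt]
\item Fix $i$ and $\ba_{-i}$, and consider all tokens of the form $((b,\ba_{-i}),i,t)$. By \eqref{eq:line}, half of them are out-tokens. For each $m$, draw an edge from the $m$th out-token to the $m$th in-token.
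\item Fix $\ba$, and consider all tokens of the form $(\ba,i,t)$. For each $m$, draw an edge from the $m$th in-token to the $m$th out-token if both exist.
\end{itemize}
Each token has at most one successor and at most one predecessor. Both can be computed in polynomial time, because a rank is a sum of polynomially many integers. Let $S$ and $P$ return these neighbors. They return their argument when the neighbor does not exist or the argument is not a token.

The last out-token at $\ba^0$ has a successor and no predecessor, and we rename it as the zero string. A solution of this $\Sink$ instance is a token with no successor. It must be an in-token at a profile with more in-tokens than out-tokens. That profile has $\sum_ig_i(\ba)<0$, and hence $\sum_i\ell_i(\ba)<0$.
\end{proof}

\subsection{Correlated equilibrium}

\begin{theorem}\label{thm:ce}
Computing an exact CE of a circuit game is in $\PPADS$.
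\end{theorem}

\begin{proof}
We follow \citet{JL15}. For nonnegative multipliers $\bs y=(y_i(b,b'))$, indexed by a player $i$ and two actions $b,b'\in\cA_i$, let
\[
\ell_i^{\bs y}(\ba)=\sum_{b'\in\cA_i}y_i(a_i,b')\,v_{i,b'}(\ba).
\]
By Farkas' lemma, a set $A\subseteq\cA$ supports an exact CE if and only if the polyhedron
\[
\mathcal Y(A)=\Bigl\{\bs y\ge0:\ \sum_i\ell^{\bs y}_i(\ba)\ge1\text{ for all }\ba\in A\Bigr\}
\]
is empty.

Given a rational $\bs y\ge0$, compute a stationary distribution $\bs x_i$ of the Markov chain on $\cA_i$ with transition rates $y_i$. It satisfies $\sum_bx_{i,b}\,y_i(b,b')=x_{i,b'}\sum_by_i(b',b)$ for all $b'$, which implies \eqref{eq:line}. Lemma~\ref{lem:purify} then returns a profile whose constraint $\bs y$ violates. We thus have a separation oracle for $\mathcal Y(\cA)$ that rejects every point, using inequalities of polynomial encoding length.

The ellipsoid method \citep{GLS88} declares emptiness after polynomially many calls. Let $A$ be the set of profiles returned. The same run is a valid run for $\mathcal Y(A)$, so $\mathcal Y(A)$ is empty. We output a basic solution of the linear program for a CE supported on $A$.
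\end{proof}

\subsection{Information-value-free coarse correlated equilibrium}

A distribution $\mu$ is an exact IVFCCE if and only if $\bs v(\mu)$ lies in the set $\Gamma$ of \eqref{eq:Gamma}. For $\bs q\in\R^d$, let $\bs q_i$ be the block of player $i$. We call $\bs q$ \emph{admissible} if each block has the form $\bs q_i=c_i\bs x_i$, where $\bs x_i\in\Delta(\cA_i)$ and $c_i$ is a real number of either sign. The functions $\ell_i(\ba)=c_i\langle\bs x_i,\bs v_i(\ba)\rangle$ satisfy \eqref{eq:line}. So for every rational admissible $\bs q$, Lemma~\ref{lem:purify} finds a profile with
\begin{equation}\label{eq:response}
\langle\bs q,\bs v(\ba)\rangle\le0 .
\end{equation}

For a symmetric matrix $\bH\succeq\mathbf I$, we use the norm $\|\bs z\|_{\bH^{-1}}=(\bs z^\top\bH^{-1}\bs z)^{1/2}$. It is at most $\|\bs z\|_2$, and it does not increase when a positive semidefinite matrix is added to $\bH$.

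\subsubsection{Secant projection}

Given a point $\bs r$ and some $\bg^0\in\Gamma$, we want a point of $\Gamma$ that is no farther from $\bs r$ than $\bg^0$ is, and whose residual points in an admissible direction.

\begin{lemma}[Secant projection]\label{lem:secant}
Let $\bH\succeq\mathbf I$, $\bs r\in\R^d$, $\bg^0\in\Gamma$ and $\eta>0$ be rational. In polynomial time, with one call to a problem in $\PPAD$, one can find a rational admissible $\bs q$ and a point $\bg\in\Gamma\cap\frac{\eta}{2d}\Z^d$ such that
\[
\|\bH\bs q\|_{\bH^{-1}}\le\|\bs r-\bg^0\|_{\bH^{-1}}
\qquad\text{and}\qquad
\|\bs r-\bg-\bH\bs q\|_2\le\eta .
\]
\end{lemma}

\begin{proof}
For mixed strategies $\bs x=(\bs x_i)_i$, let $\bX$ be the $d\times n$ matrix whose $i$th column is $\bs x_i$ on block $i$ and zero elsewhere. Define
\[
\bs q(\bs x)=\bX(\bX^\top\bH\bX)^{-1}\bX^\top(\bs r-\bg^0),\qquad
\bs p(\bs x)=\bs r-\bH\bs q(\bs x).
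\]
The vector $\bs q=\bs q(\bs x)$ is admissible. The point $\bs p=\bs p(\bs x)$ satisfies $\bX^\top(\bs p-\bg^0)=0$, that is,
\begin{equation}\label{eq:secant}
\langle\bs x_i,\bs p_i\rangle=\langle\bs x_i,\bg_i^0\rangle\qquad\text{for all }i.
\end{equation}
Hence $\langle\bs q,\bs p-\bg^0\rangle=0$, and
\begin{equation}\label{eq:pythagoras}
\|\bs r-\bg^0\|^2_{\bH^{-1}}=\|\bH\bs q\|^2_{\bH^{-1}}+\|\bs p-\bg^0\|^2_{\bH^{-1}} .
\end{equation}
This proves the first inequality for every $\bs x$. It also shows that $\|\bs p\|_2$ and $\|\bg^0\|_2$ are at most $\Lambda=1+\|\bg^0\|_1+\tr(\bH)\|\bs r-\bg^0\|_1$. It remains to choose $\bs x$ so that $\xi_i=\max_bp_{i,b}$ is close to zero for every $i$.

Let $\bs x_i^0$ be the point mass on an action $b$ with $\gamma^0_{i,b}=0$. For $\bs y_i\in\Delta(\cA_i)$ and $t_i\in[0,1]$, set $\bs x_i=(1-t_i)\bs x_i^0+t_i\bs y_i$. Consider the map $(\bs y,\bs t)\mapsto(\bs y',\bs t')$ given by
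\[
\bs y_i'=\Pi_{\Delta(\cA_i)}(\bs y_i+\bs p_i),\qquad t_i'=\Pi_{[0,1]}(t_i+\xi_i),
\]
where $\Pi$ denotes Euclidean projection. Since $\bX^\top\bH\bX\succeq\mathbf I/d$ for every $\bs x$, this map meets the conditions of Theorem~\ref{thm:brouwer}. Take a point that it moves by at most $\delta=\eta/(10\Lambda d)$. We claim that $|\xi_i|\le5\Lambda\delta$ for all $i$. This is clear if $|\xi_i|\le\delta$, which leaves two cases.

If $\xi_i<-\delta$, then $t_i'=0$, and so $t_i\le\delta$. By \eqref{eq:secant},
\[
\xi_i\ge\langle\bs x_i,\bs p_i\rangle=t_i\langle\bs y_i,\bg_i^0\rangle\ge-\Lambda\delta .
\]

If $\xi_i>\delta$, then $t_i'=1$, and so $t_i\ge1-\delta$. For every $\bs z\in\Delta(\cA_i)$, the projection inequality gives $\langle\bs p_i,\bs z-\bs y_i'\rangle\le\langle\bs y_i'-\bs y_i,\bs z-\bs y_i'\rangle\le2\delta$. Therefore
\[
\xi_i\le\langle\bs y_i,\bs p_i\rangle+3\Lambda\delta
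\le\langle\bs x_i,\bs p_i\rangle+5\Lambda\delta
=\langle\bs x_i,\bg^0_i\rangle+5\Lambda\delta\le5\Lambda\delta ,
\]
where the last step uses $\bg^0\le0$. This proves the claim.

Let $\gamma_{i,b}$ be $p_{i,b}-\xi_i$ rounded up to a multiple of $\eta/(2d)$. Then $\bg\in\Gamma$. Each coordinate of $\bs p-\bg$ has absolute value at most $5\Lambda\delta+\eta/(2d)=\eta/d$, so $\|\bs p-\bg\|_2\le\eta$.
\end{proof}

\subsubsection{The algorithm}

The algorithm has $M$ phases of $K=8M$ rounds each, and it uses $\eta=1/(4K^2)$. It starts from $\bH=\mathbf I$ and $\bs r=\bg=\bs 0$. The matrix $\bH$ stays fixed during a phase. Round $t$ does the following.
\begin{enumerate}[itemsep=2pt]
\item Apply Lemma~\ref{lem:secant} with $\bg^0$ equal to the current $\bg$. This gives $\bs q$ and a new $\bg$.
\item Find a profile $\ba^t$ that satisfies \eqref{eq:response}. If $\bs v(\ba^t)=\bs 0$, output $\ba^t$, which is an exact IVFCCE.
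\item Choose a power of two $s_t$ such that $\bs g_t=s_t\bs v(\ba^t)$ has $\frac12\le\|\bs g_t\|_{\bH^{-1}}\le1$. Add $\bs g_t/K$ to $\bs r$.
\end{enumerate}
At the end of each phase, we add $\frac1K\sum_t\bs g_t\bs g_t^\top$ to $\bH$, where the sum is over the rounds of that phase. Below we assume that the algorithm does not stop early.

\begin{lemma}[Approach]\label{lem:approach}
After every round, $\|\bs r-\bg\|_{\bH^{-1}}\le\frac12$.
\end{lemma}

\begin{proof}
Suppose that the distance before a round is $D\le\frac12$. Since $\langle\bs q,\bs g_t\rangle\le0$, Lemma~\ref{lem:secant} bounds the distance after the round by
\[
\|\bH\bs q+\bs g_t/K\|_{\bH^{-1}}+\eta\le\sqrt{D^2+K^{-2}}+\eta .
\]
The square of this bound is at most $D^2+K^{-2}+2\eta+\eta^2\le D^2+2K^{-2}$. Updating $\bH$ does not increase the distance. By induction, the squared distance after at most $KM$ rounds is at most $2M/K=\frac14$.
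\end{proof}

\begin{lemma}[Growth]\label{lem:growth}
Let $s_{\max}=\max_ts_t$. Then $1+Ms_{\max}^2\ge(5/4)^{M/d}$. Moreover, the algorithm runs in time polynomial in $M$ and the input length, apart from its oracle calls.
\end{lemma}

\begin{proof}
Let $\mathbf W$ be the matrix added at the end of a phase. Then $\tr(\bH^{-1}\mathbf W)\ge\frac14$, so
\[
\det(\bH+\mathbf W)\ge\bigl(1+\tr(\bH^{-1}\mathbf W)\bigr)\det\bH\ge\tfrac54\det\bH .
\]
Since $\|\bs v(\ba)\|_2^2\le d$, the final matrix has trace at most $d(1+Ms_{\max}^2)$. The inequality $\det\bH\le(\tr(\bH)/d)^d$ now gives the first claim.

We also have $\mathbf W\preceq\bH$, so $\bH\preceq2^M\mathbf I$ throughout. Each nonzero $\bs v(\ba)$ has Euclidean norm between $1/B$ and $\sqrt d$. Hence $1/(2\sqrt d)\le s_t\le2^{M/2}B$, and the entries of $\bH$ and $\bs r$ have polynomial length. The point $\bg$ lies on a fixed grid, and it is within Euclidean distance $2^{M/2}$ of $\bs r$ by Lemma~\ref{lem:approach}. So it has polynomial length too. The vector $\bs q$ is used only in its own round.
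\end{proof}

\begin{theorem}\label{thm:ivf}
Computing an exact IVFCCE of a circuit game is in $\PPADS$.
\end{theorem}

\begin{proof}
Consider the final values
\[
\bs r=\frac1K\sum_t\bs g_t,\qquad\bH=\mathbf I+\frac1K\sum_t\bs g_t\bs g_t^\top ,
\]
and let $\bs z=\bH^{-1}(\bs r-\bg)$. Lemma~\ref{lem:approach} gives $\|\bs z\|_2\le(\bs z^\top\bH\bs z)^{1/2}\le\frac12$. By Cauchy--Schwarz, it also gives
\[
|\langle\bs g_t,\bs z\rangle|\le\|\bs g_t\|_{\bH^{-1}}\,\|\bs r-\bg\|_{\bH^{-1}}\le\tfrac12 .
\]
Expanding the identity $\bs r-\bg=\bH\bs z$, we obtain
\[
\bg+\bs z=\sum_t\tau_t\,\bs v(\ba^t),\qquad\text{where}\quad
\tau_t=\frac{s_t}{K}\bigl(1-\langle\bs g_t,\bs z\rangle\bigr)\ge\frac{s_t}{2K}.
\]
Let $Z=\sum_t\tau_t$, and let $\mu$ give probability $\tau_t/Z$ to $\ba^t$. Then $\bs v(\mu)=(\bg+\bs z)/Z$. Since $\bg\in\Gamma$,
\[
|\Reg_i(\mu)|\le\frac1{2Z}\le\frac{8M}{s_{\max}}\qquad\text{for every }i .
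\]
By Lemma~\ref{lem:growth}, this is at most $\epsilon$ for some $M=O(d\log(2d/\epsilon))$. Lemma~\ref{lem:round} in the appendix turns $\mu$ into an exact IVFCCE, for an $\epsilon$ with $\log(1/\epsilon)=O(d\log(2dB))$.

The algorithm thus has $O(d^4\log^2(2dB))$ rounds. Each round makes one call to $\PPAD$ and at most one call to $\Sink$. Theorem~\ref{thm:turing} completes the proof.
\end{proof}

Theorems~\ref{thm:ce} and~\ref{thm:ivf} together are Main Result~\ref{main:member}.

\begin{proof}[Proof of Corollary~\ref{cor:complete}]
Each of the four equilibria is a CCE with the same $\epsilon$, and exact equilibria are approximate ones. So Main Result~\ref{main:hard} gives all the hardness claims. Main Result~\ref{main:member} gives membership for CCE, CE and IVFCCE. If player $i$ has two actions, her best swap gains $\max\{0,v_{i,0}(\mu)\}+\max\{0,v_{i,1}(\mu)\}$. In two-action games, an exact IVFCCE is therefore an exact IVFCE.
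\end{proof}

Finally, we return to the setting of \citet{AZ26}. With the polynomial expectation property, a profile satisfying \eqref{eq:response} can be found in polynomial time by conditional expectations, as in their purification lemma. Only the secant projection then needs an oracle.

\begin{corollary}\label{cor:pe}
Under the polynomial expectation property, an exact IVFCCE can be computed in polynomial time with $O(d^4\log^2(2dB))$ calls to the problem of Lemma~\ref{lem:secant}.
\end{corollary}

The input to that problem is a positive definite matrix, two vectors and a tolerance. A polynomial-time algorithm for it would solve IVFCCE in their setting, and hence P-LCP. If their conjecture holds, it is $\CLS$-hard under Turing reductions.

\begin{thebibliography}{99}\small

\bibitem[Anagnostides and Zheng(2026)]{AZ26}
I.~Anagnostides and W.~Zheng. Algorithmic collusion and the complexity of information-value-free equilibria. arXiv:2609.22757, 2026.

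\bibitem[Anagnostides et~al.(2026)]{ADFGSZ26}
I.~Anagnostides, C.~Daskalakis, G.~Farina, N.~Golowich, T.~Sandholm, and B.~H.~Zhang. Fixed sets and the hardness of computing correlated equilibria. arXiv:2610.28141, 2026.

\bibitem[Aumann(1974)]{Aum74}
R.~J.~Aumann. Subjectivity and correlation in randomized strategies. \emph{J. Math. Econom.}, 1974.

\bibitem[Babichenko and Barman(2015)]{BB15}
Y.~Babichenko and S.~Barman. Query complexity of correlated equilibrium. \emph{ACM Trans. Econ. Comput.}, 2015.

\bibitem[Babichenko and Rubinstein(2021)]{BR21}
Y.~Babichenko and A.~Rubinstein. Settling the complexity of Nash equilibrium in congestion games. In \emph{STOC}, 2021.

\bibitem[Beame et~al.(1998)]{BCEIP98}
P.~Beame, S.~Cook, J.~Edmonds, R.~Impagliazzo, and T.~Pitassi. The relative complexity of NP search problems. \emph{J. Comput. System Sci.}, 1998.

\bibitem[Blackwell(1956)]{Bla56}
D.~Blackwell. An analog of the minimax theorem for vector payoffs. \emph{Pacific J. Math.}, 1956.

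\bibitem[Buss and Johnson(2012)]{BJ12}
S.~R.~Buss and A.~S.~Johnson. Propositional proofs and reductions between NP search problems. \emph{Ann. Pure Appl. Logic}, 2012.

\bibitem[Calvano et~al.(2020)]{CCDP20}
E.~Calvano, G.~Calzolari, V.~Denicol\`o, and S.~Pastorello. Artificial intelligence, algorithmic pricing, and collusion. \emph{Amer. Econom. Rev.}, 2020.

\bibitem[Cheval et~al.(2026)]{CHPS26}
V.~Cheval, F.~Horn, S.~Paul, and M.~Shirmohammadi. Computing normal-form correlated equilibria in extensive-form games is in PPAD. arXiv:2611.34897, 2026.

\bibitem[Dadush et~al.(2020)]{DVZ20}
D.~Dadush, L.~A.~V\'egh, and G.~Zambelli. Rescaling algorithms for conic feasibility. \emph{Math. Oper. Res.}, 2020.

\bibitem[Dunkel and Schulz(2008)]{DS08}
J.~Dunkel and A.~S.~Schulz. On the complexity of pure-strategy Nash equilibria in congestion and local-effect games. \emph{Math. Oper. Res.}, 2008.

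\bibitem[Etessami and Yannakakis(2010)]{EY10}
K.~Etessami and M.~Yannakakis. On the complexity of Nash equilibria and other fixed points. \emph{SIAM J. Comput.}, 2010.

\bibitem[Fearnley(2026)]{Fea26}
J.~Fearnley. How OpenAI solved the $L_\infty$-norm contraction problem in polynomial time. arXiv:2612.02217, 2026.

\bibitem[G\"o\"os et~al.(2024)]{GHJMPRT24}
M.~G\"o\"os, A.~Hollender, S.~Jain, G.~Maystre, W.~Pires, R.~Robere, and R.~Tao. Separations in proof complexity and TFNP. \emph{J. ACM}, 2024.

\bibitem[Gr\"otschel et~al.(1988)]{GLS88}
M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem[Hart and Mas-Colell(2000)]{HM00}
S.~Hart and A.~Mas-Colell. A simple adaptive procedure leading to correlated equilibrium. \emph{Econometrica}, 2000.

\bibitem[Hart and Nisan(2018)]{HN18}
S.~Hart and N.~Nisan. The query complexity of correlated equilibria. \emph{Games Econom. Behav.}, 2018.

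\bibitem[Hart and Schmeidler(1989)]{HS89}
S.~Hart and D.~Schmeidler. Existence of correlated equilibria. \emph{Math. Oper. Res.}, 1989.

\bibitem[Hartline et~al.(2024)]{HLZ24}
J.~D.~Hartline, S.~Long, and C.~Zhang. Regulation of algorithmic collusion. In \emph{Symposium on Computer Science and Law}, 2024.

\bibitem[Hartline et~al.(2026)]{HWZ26}
Hartline, Wang, and Zhang. In \emph{EC}, 2026. Cited as described by \citet{AZ26}.

\bibitem[Hazan et~al.(2007)]{HAK07}
E.~Hazan, A.~Agarwal, and S.~Kale. Logarithmic regret algorithms for online convex optimization. \emph{Machine Learning}, 2007.

\bibitem[Jawale et~al.(2021)]{JKKZ21}
R.~Jawale, Y.~T.~Kalai, D.~Khurana, and R.~Zhang. SNARGs for bounded depth computations and PPAD hardness from sub-exponential LWE. In \emph{STOC}, 2021.

\bibitem[Jiang and Leyton-Brown(2015)]{JL15}
A.~X.~Jiang and K.~Leyton-Brown. Polynomial-time computation of exact correlated equilibrium in compact games. \emph{Games Econom. Behav.}, 2015.

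\bibitem[Karp(1972)]{Kar72}
R.~M.~Karp. Reducibility among combinatorial problems. In \emph{Complexity of Computer Computations}, 1972.

\bibitem[Kontogiannis et~al.(2026)]{KPPY26}
A.~Kontogiannis, I.~Panageas, V.~Pollatos, and J.~Yan. Finding a positive index Nash equilibrium is PPADS-complete. arXiv:2609.23879, 2026.

\bibitem[Ma et~al.(2026)]{MVV26}
H.~Ma, L.~A.~V\'egh, and A.~Vladu. Newton steps are faster for linear complementarity problems. arXiv:2611.07815, 2026.

\bibitem[Nau and McCardle(1990)]{NM90}
R.~F.~Nau and K.~F.~McCardle. Coherent behavior in noncooperative games. \emph{J. Econom. Theory}, 1990.

\bibitem[Papadimitriou(1994)]{Pap94}
C.~H.~Papadimitriou. On the complexity of the parity argument and other inefficient proofs of existence. \emph{J. Comput. System Sci.}, 1994.

\bibitem[Papadimitriou and Roughgarden(2008)]{PR08}
C.~H.~Papadimitriou and T.~Roughgarden. Computing correlated equilibria in multi-player games. \emph{J. ACM}, 2008.

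\bibitem[Schoenebeck and Vadhan(2012)]{SV12}
G.~Schoenebeck and S.~Vadhan. The computational complexity of Nash equilibria in concisely represented games. \emph{ACM Trans. Comput. Theory}, 2012.

\end{thebibliography}

\appendix

\section{From exponential precision to exact solutions}

\begin{lemma}[Rounding]\label{lem:round}
Let $m=d+n+1$ and $\epsilon<B^{-1}(mB)^{-m}$. From an explicit $\epsilon$-IVFCCE $\mu$, one can compute in polynomial time an exact IVFCCE supported on at most $m$ profiles.
\end{lemma}

\begin{proof}
Let $A$ be the support of $\mu$, and choose $b_i\in\cA_i$ with $v_{i,b_i}(\mu)=\Reg_i(\mu)$. Consider the linear program that minimizes $t\ge0$ over $\nu\in\Delta(A)$ subject to
\[
Bv_{i,b}(\nu)\le t\quad\text{for all }i\text{ and }b,\qquad\quad
Bv_{i,b_i}(\nu)\ge-t\quad\text{for all }i .
\]
The pair $(\mu,B\epsilon)$ is feasible, so the optimum is less than $(mB)^{-m}$. After adding slack variables, the program has $m$ equations with integer coefficients of absolute value at most $B$. By Cramer's rule, the value of $t$ at an optimal basic solution is a rational number with denominator at most $(mB)^m$. It is therefore zero. The corresponding $\nu$ has at most $m$ positive entries, and $\Reg_i(\nu)=0$ for every $i$.
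\end{proof}

\end{document}
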